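\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\Brown}{\mathrm{Brown}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Free real and imaginary parts]{The Brown measure of an element with freely independent real and imaginary parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Brown measure of $x_1+ix_2$ for arbitrary freely independent self-adjoint elements $x_1$ and $x_2$ with finite logarithmic moments. Apart from two elementary degenerate cases, it consists of finitely many explicit atoms and a strictly positive, real-analytic density on an open set $\Omega$. Both $\Omega$ and the density are obtained from a system of scalar equations. If $x_1$ and $x_2$ are bounded, the support is the whole spectrum. This extends the theorem of Hall and Ho, in which $x_2$ is semicircular, and proves the general prediction of Jarosz and Nowak.

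We also show that this measure is the almost sure limit of the eigenvalue distribution of $X_1^N+iX_2^N$, whenever $X_1^N$ and $X_2^N$ are independent Hermitian matrices, one of them is unitarily invariant, and their eigenvalue distributions converge to the laws of $x_1$ and $x_2$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Non-normal sums of random matrices}

Let $X$ and $Y$ be large independent Hermitian random matrices, with $Y$ unitarily invariant. The limiting eigenvalue distribution of $X+Y$ is a free convolution, which subordination computes for any pair of limiting laws. The matrix $X+iY$ poses two separate problems. One must compute the Brown measure of the limiting operator, and one must prove that the eigenvalues follow that measure.

Jarosz and Nowak \cite{JN1,JN2} proposed a nonrigorous algorithm for the first problem. Rigorous solutions have required a special law for one of the summands. Hall and Ho \cite{HH} treated a semicircular imaginary part, and their work was extended in \cite{Ho1,Ho2,Zhong,BYZ}. Lehner, Nica, Szpojankowski, and Zhong \cite{LNSZ} treated a free Poisson imaginary part, under a hypothesis on the real part.

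In this paper we solve both problems for \textit{arbitrary} laws of the two summands. Section \ref{previous.sec} compares the results with earlier work.

\subsection{Statement of results}

Let $x_1$ and $x_2$ be freely independent self-adjoint operators affiliated with a tracial von Neumann algebra $(\mathcal A,\tau)$, with laws $\mu_1$ and $\mu_2$, and put
\[
T=x_1+ix_2 .
\]
We always suppose that
\begin{equation}
\int_\R\log(1+|x|)\,d\mu_j(x)<\infty,\qquad j=1,2. \label{logMoment}
\end{equation}
This is exactly the condition under which the Brown measure of $T$ is defined in \cite{HS}. Except in Theorem \ref{matrix.thm} and Sections \ref{Brown.sec} and \ref{matrix.sec}, we also make the following assumption.

\begin{assumption}\label{standing}
Neither $\mu_1$ nor $\mu_2$ is a $\delta$-measure, and at least one of them has three or more points in its support.
\end{assumption}

The excluded cases are already understood, and in them the Brown measure is singular. If some $\mu_j$ is a $\delta$-measure, then $T$ is normal with spectrum in a line. If both laws have two-point support, we may translate so that $x_1^2$ and $x_2^2$ are scalars. Then $T^2$ has scalar real part, so the spectrum of $T$ lies on a (possibly degenerate) hyperbola. Zhou \cite{Zhou1} computed the Brown measure in that case.

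Let
\[
G_j(z)=\int_\R\frac{d\mu_j(x)}{z-x},\qquad F_j(z)=\frac1{G_j(z)},
\]
and write $j'=3-j$ for the index other than $j$. Given $\lambda=a_1+ia_2$, we look for $z_1,z_2$ in the upper half-plane $\C^+$ and $m_1,m_2>0$ with $m_1+m_2=1$, such that
\begin{gather}
z_j=a_j+m_jF_j(z_j),\qquad j=1,2,\label{sys1}\\
|G_1(z_1)|=|G_2(z_2)|=:r,\label{sys2}\\
(\Re G_1(z_1))^2+(\Re G_2(z_2))^2<r^2.\label{sys3}
\end{gather}
Let $\Omega$ be the set of $\lambda$ for which a solution exists. For a solution, we put
\begin{equation}
g_1=\Re G_1(z_1),\qquad g_2=\Re G_2(z_2),\qquad g_3=\sqrt{r^2-g_1^2-g_2^2}.\label{gIntro}
\end{equation}
Finally, let
\[
\theta(\lambda)=\mu_1(\{a_1\})+\mu_2(\{a_2\})-1,\qquad E=\{\lambda\in\C\mid\theta(\lambda)\ge0\}.
\]
The set $E$ is finite, since $\mu_j(\{a_j\})\geq1-\max_x\mu_{j'}(\{x\})>0$ on $E$.

\begin{theorem}\label{main.thm}
Under Assumption \ref{standing}, we have the following.
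\begin{enumerate}
\item The set $\Omega$ is open. For $\lambda\in\Omega$, the solution of \eqref{sys1}--\eqref{sys3} is unique and is a real-analytic function of $\lambda$.
\item The Brown measure of $x_1+ix_2$ is
\[
\sum_{\lambda\in E}\theta(\lambda)\,\delta_\lambda+1_\Omega\,w\,da_1\,da_2,
\qquad w=\frac1{2\pi}\left(\frac{\partial g_1}{\partial a_1}+\frac{\partial g_2}{\partial a_2}\right).
\]
\item The density $w$ is strictly positive on $\Omega$. Indeed, if
\[
\gamma_j=\frac{F_j'(z_j)}{1-m_jF_j'(z_j)},\qquad\Gamma=\Re(\gamma_1+\gamma_2),
\]
then $\Gamma>0$ and
\begin{equation}
2\pi w=\Gamma g_3^2+\frac1\Gamma\sum_{j=1}^2\bigl(\Im G_j(z_j)\,\Im\gamma_j+g_j\Re\gamma_{j'}\bigr)^2.\label{density}
\end{equation}
\item If $x_1$ and $x_2$ are bounded, the closed support of the Brown measure equals the spectrum of $x_1+ix_2$.
\end{enumerate}
\end{theorem}

In particular, the Brown measure has no singular continuous part, however irregular $\mu_1$ and $\mu_2$ may be. The rule for the atoms has the same form as the rule of Bercovici and Voiculescu \cite{BV} for $x_1+x_2$.

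Our second theorem does not need Assumption \ref{standing}.

\begin{theorem}\label{matrix.thm}
For each $N$, let $X_1^N$ and $X_2^N$ be independent $N\times N$ Hermitian random matrices, with the law of $X_2^N$ invariant under unitary conjugation. Suppose that the empirical eigenvalue distribution of $X_j^N$ converges weakly to $\mu_j$ almost surely. Then the empirical eigenvalue distribution of $X_1^N+iX_2^N$ converges weakly to $\Brown(x_1+ix_2)$ almost surely.
\end{theorem}

No bound on the norms of the matrices and no rate of convergence is required.

\subsection{Method of proof}

We treat $\lambda$ and the regularization parameter $\eta$ together as a point of a half-space in $\R^3$. Matrix-valued subordination \cite{BMS}, which was applied to Brown measures in \cite{BSS}, then becomes a fixed-point problem in this half-space. It resembles the scalar problem in \cite{BB}, with the functions $F_j(z)-z$ now rotated about two perpendicular axes. The set $\Omega$ consists of those $\lambda$ for which the fixed point remains in the open half-space at $\eta=0$.

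The main difficulty is to exclude mass outside $\Omega$, since we know nothing about the regularity of $\partial\Omega$. We do this with an energy identity for the linearized equations. It bounds the second $\lambda$-derivatives of the regularized logarithmic potential, uniformly in $\eta$, away from a small exceptional set that we analyze directly.

Theorem \ref{matrix.thm} rests on an inequality for the small singular values of $A+iUBU^*$, where $U$ is Haar unitary (Proposition \ref{small.prop}). We prove it by moving $U$ off the unitary group and applying Jensen's formula.

\subsection{Comparison to previous results}\label{previous.sec}

When $x_2$ is semicircular, Theorem \ref{main.thm} reduces to \cite[Theorem 1.2]{HH} and its unbounded version \cite{Ho2}; see Section \ref{examples.sec}. The PDE used in those papers depends on $x_2$ being a free Brownian motion. The papers \cite{Zhong,BYZ} go in another direction, which we do not cover: one summand need not be self-adjoint, while the other is elliptic or triangular elliptic. We also do not give an analog of the push-forward theorem of \cite{HH}. Results like Point 4 for circular and elliptic summands are in \cite{HH2}.

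The closest work to Theorem \ref{main.thm} is \cite{LNSZ}, which uses an explicit left inverse of the subordination function in the free Poisson case. There the real part is bounded and satisfies a condition on its support, and the absence of mass on the boundary of the domain is left as a conjecture. We return to this in Section \ref{poisson.sec}. For finitely supported laws, Zhou \cite{Zhou3} studied the Jarosz--Nowak description of the support as a heuristic.

Theorem \ref{matrix.thm} was proved for matrices with two-point spectra in \cite{Zhou2}. Collins, Kitagawa, Miyagawa, Yuan, and Zhong \cite{CKMYZ} recently proved convergence to the Brown measure, and equality of support and spectrum, for all polynomials in independent GUE matrices. Han \cite{Han} extended the convergence to a class of Wigner matrices. Those theorems do not allow arbitrary spectra for the summands. Our proof shares with \cite{CKMYZ} the idea of using subharmonicity to introduce a Ginibre component, and regularization by Ginibre matrices goes back to \'Sniady \cite{Sn}.

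\section{The Brown measure formalism}\label{Brown.sec}

Let $e_1,e_2,e_3$ be the standard basis of $\R^3$. We identify $\C$ with the span of $e_1$ and $e_2$, so that a vector has a \textbf{horizontal part} in $\C$ and a \textbf{height}. Let $\HH$ be the set of points $q=(\lambda,\eta)=(a_1,a_2,\eta)$ with $\eta>0$, and define
\[
S(q)=\tfrac12\tau[\log(|T-\lambda|^2+\eta^2)],\qquad S_0(\lambda)=\lim_{\eta\to0^+}S(\lambda,\eta).
\]
By \cite{Br,HS}, $S_0$ is subharmonic and
\[
\Brown(T)=\frac1{2\pi}\Delta S_0
\]
is a probability measure. The limit is monotone, so it also holds in $L^1_{\mathrm{loc}}$. For a matrix with the normalized trace, $\Brown(T)$ is the empirical eigenvalue distribution.

Put
\[
M(q)=\begin{pmatrix}i\eta&\lambda\\ \bar\lambda&i\eta\end{pmatrix},\qquad \mathsf x_j=M(e_j)\otimes x_j,\qquad\mathsf E=\mathrm{id}\otimes\tau .
\]
The map $M$ is real-linear on $\R^3$ and $M(q)^{-1}=M(q/|q|^2)^*$. Block inversion gives
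\begin{equation}
\mathsf E[(M(q)-\mathsf x_1-\mathsf x_2)^{-1}]=M(\bg(q))^*,\label{resolvent}
\end{equation}
where the components of $\bg=(g_1,g_2,g_3)$ are
\[
g_1+ig_2=\tau[(\lambda-T)(|T-\lambda|^2+\eta^2)^{-1}],\qquad g_3=\eta\,\tau[(|T-\lambda|^2+\eta^2)^{-1}]>0.
\]
Note that $|\bg|\le1/\eta$. Theorem \ref{domain.thm} will show that this notation is consistent with \eqref{gIntro}.

We handle unbounded operators by truncation. Replace $x_j$ by $\max(-n,\min(x_j,n))$, and let $\epsilon_n=\sum_j\mu_j(\{|x|>n\})$. The resolvent in \eqref{resolvent} changes by an operator of norm at most $2/\eta$, whose range projection has normalized trace at most $\epsilon_n$. Hence, with an absolute constant $C$,
\begin{equation}
|\bg(q)-\bg^{(n)}(q)|\le C\epsilon_n/\eta.\label{truncate}
\end{equation}

We have $\nabla S=\bg$ on $\HH$. For bounded operators this follows by differentiating the logarithm \cite[Lemma 1.1]{Br}. In general, the laws of $|T^{(n)}-\lambda|$ converge weakly to that of $|T-\lambda|$, and each gives mass at most $\epsilon_t$ to $(2t+|\lambda|,\infty)$. So $S^{(n)}\to S$ pointwise by \eqref{logMoment}, and \eqref{truncate} lets us pass to the limit.

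\section{The subordination equations}

\subsection{Functions of one variable}

The function $h_j(z)=F_j(z)-z$ has a Nevanlinna representation
\begin{equation}
h_j(z)=b_j+\int_\R\left(\frac1{x-z}-\frac x{1+x^2}\right)d\rho_j(x),\label{Nev}
\end{equation}
where $b_j\in\R$ and $\int(1+x^2)^{-1}d\rho_j<\infty$. If $\rho_j=0$, then $\mu_j$ is a $\delta$-measure. If $\rho_j$ is a point mass, then $G_j$ is rational of degree two, so $\mu_j$ has two-point support. By Assumption \ref{standing}, then, both $\rho_j$ are nonzero and at least one is not a point mass.

For $\zeta\in\C$ and $z\in\C^+$, set
\[
P_j(\zeta)=\int_\R\frac{d\rho_j(x)}{|x-\zeta|^2}\in(0,\infty],\qquad\kappa_j(z)=\frac{h_j'(z)}{P_j(z)}.
\]
The function $P_j$ is bounded away from zero on bounded sets, and it is lower semicontinuous by Fatou's lemma. On $\C^+$ we have
\begin{equation}
1+P_j(z)=\frac{\Im F_j(z)}{\Im z}=|F_j(z)|^2\int_\R\frac{d\mu_j(x)}{|z-x|^2}.\label{onePlusP}
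\end{equation}
We will often use the fact that a bounded sequence in $L^2$ that converges almost everywhere also converges weakly.

\begin{lemma}\label{one.lem}
Fix $j$, omit it from the notation, and let $L>0$.
\begin{enumerate}
\item On $\C^+$ we have $|\kappa|\le1$ and $\kappa\ne1$. If $\rho$ is not a point mass, then $|\kappa|<1$.
\item There is a constant $C$ such that, for $z\in\C^+$ with $|z|\le L$ and $P(z)\le L$,
\begin{equation}
(\Im z)^2\le C\bigl(1-|\kappa|^2+|1-\kappa|^2\bigr)\label{kappa1}
\end{equation}
and, if $\rho$ is not a point mass,
\begin{equation}
|1-\kappa|^2\le C(1-|\kappa|^2).\label{kappa2}
\end{equation}
\item Formula \eqref{Nev} defines $h$ on the closed set $\{P\le L\}\subset\C$. As $\zeta'\to\zeta$ within this set,
\[
\frac{h(\zeta')-h(\zeta)}{\zeta'-\zeta}\longrightarrow h'(\zeta):=\int_\R\frac{d\rho(x)}{(x-\zeta)^2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
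Let $v=\Im z$ and $\xi(x)=1/(x-z)$. Let $\langle\cdot\rangle$ denote the mean for the probability measure $|\xi|^2d\rho/P(z)$. Then $\kappa=\langle1+2iv\xi\rangle$, and $1+2iv\xi=(x-\bar z)/(x-z)$ has modulus one. Therefore
\[
|1-\kappa|^2=4v^2|\langle\xi\rangle|^2,\qquad1-|\kappa|^2=4v^2\langle|\xi-\langle\xi\rangle|^2\rangle .
\]
Since $\Im\xi>0$ and $\xi$ is injective, Point 1 follows. The sum of the two quantities is
\[
4v^2\langle|\xi|^2\rangle\ge\frac{4v^2}L\int_\R\frac{d\rho(x)}{(|x|+L)^4},
\]
which gives \eqref{kappa1}. Their ratio is
\[
\frac{1-|\kappa|^2}{|1-\kappa|^2}=\frac1{P(z)}\int_\R\frac{|x-z-1/\langle\xi\rangle|^2}{|x-z|^4}\,d\rho(x)\ge\frac1L\min_{c\in\C}\int_\R\frac{|x-c|^2}{(|x|+L)^4}\,d\rho(x).
\]
The minimum is positive unless $\rho$ is a point mass, and this gives \eqref{kappa2}.

In Point 3, the integral \eqref{Nev} converges by the Cauchy--Schwarz inequality. The difference quotient equals $\int(x-\zeta')^{-1}(x-\zeta)^{-1}d\rho$, and $(x-\zeta')^{-1}\to(x-\zeta)^{-1}$ weakly in $L^2(\rho)$.
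\end{proof}

\subsection{The equations in the half-space}

Each $\omega\in\HH$ can be written uniquely as $\omega=ue_j+v\nu$, where $v>0$ and $\nu$ is a unit vector perpendicular to $e_j$. Identify the plane $\Pi_j=\mathrm{span}(e_j,\nu)$ with $\C$ by $e_j\mapsto1$ and $\nu\mapsto i$, so that $\omega$ corresponds to $z=u+iv\in\C^+$. Let $H_j(\omega)$ be the vector in $\Pi_j$ corresponding to $h_j(z)$.

The map $H_j:\HH\to\HH$ is real analytic, and it multiplies the components perpendicular to $e_j$ by $P_j(z)$. Its derivative is
\begin{equation}
DH_j=P_j(z)K_j,\label{DH}
\end{equation}
where $K_j$ is multiplication by $\kappa_j(z)$ on $\Pi_j$ and is the identity on $\Pi_j^\perp$. In particular, $\|K_j\|\le1$. We consider the equations
\begin{equation}
\omega_2=q+H_1(\omega_1),\qquad\omega_1=q+H_2(\omega_2),\qquad\omega_1,\omega_2\in\HH.\label{sub}
\end{equation}

\begin{theorem}\label{sub.thm}
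For $q\in\HH$, the equations \eqref{sub} have exactly one solution. It is real analytic in $q$, and
\begin{equation}
\omega_1+\omega_2-q=\bg(q)/|\bg(q)|^2.\label{fg}
\end{equation}
\end{theorem}

We first record some identities that hold for any solution of \eqref{sub} with $\eta\geq0$. Let $z_j\in\C^+$ correspond to $\omega_j$ in $\Pi_j$. Write $P_j$ and $\kappa_j$ for the values at $z_j$, and put
\[
\bff=(f_1,f_2,f_3)=\omega_1+\omega_2-q,\qquad m_j=\frac1{1+P_j},\qquad\delta=m_1+m_2-1.
\]

\begin{lemma}\label{algebra.lem}
The vector $\bff$ lies in $\Pi_j$, where it corresponds to $F_j(z_j)$. Moreover,
\begin{gather}
\delta=\eta/f_3=m_1m_2(1-P_1P_2),\label{delta}\\
\Re z_j=a_j+(1-m_{j'})f_j,\qquad\Im z_j=m_j\Im F_j(z_j),\label{zj}\\
|z_j-a_j|\le m_j|\bff|.\label{zBound}
\end{gather}
Consequently, if $q$ and $\bff$ stay bounded, then the $z_j$ stay bounded and the $P_j$ stay in a compact subset of $(0,\infty)$.
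\end{lemma}

\begin{proof}
We have $\bff=\omega_j+H_j(\omega_j)$. This proves the first claim, and it shows that the components of $\omega_j$ perpendicular to $e_j$ are $m_j$ times those of $\bff$. Taking components in $\omega_1+\omega_2=q+\bff$ now gives \eqref{delta} and \eqref{zj}. Since $\delta\ge0$, we have $0<1-m_{j'}\le m_j$, and \eqref{zBound} follows. Finally, $P_j$ is bounded away from zero when $z_j$ is bounded, and $P_1P_2\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sub.thm}]
Suppose first that the $x_j$ are bounded. The elements $\mathsf x_1$ and $\mathsf x_2$ are self-adjoint and free over $M_2(\C)$. Put $\mathsf h_j(b)=\mathsf E[(b-\mathsf x_j)^{-1}]^{-1}-b$. For $\Im b>0$, Theorem 2.2 of \cite{BMS} states that the iterates of
\[
\mathsf w\mapsto b+\mathsf h_2(b+\mathsf h_1(\mathsf w))
\]
converge, from any starting point with positive imaginary part, to a fixed point $\mathsf w_1$. It also states that, with $\mathsf w_2=b+\mathsf h_1(\mathsf w_1)$,
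\[
\mathsf E[(b-\mathsf x_1-\mathsf x_2)^{-1}]=(\mathsf w_1+\mathsf w_2-b)^{-1}.
\]
Now
\[
\mathsf E[(M(\omega)-\mathsf x_j)^{-1}]=M\left(\int_\R\frac{\omega-xe_j}{|\omega-xe_j|^2}\,d\mu_j(x)\right)^{\!*},
\]
and the integral corresponds to $\overline{G_j(z)}$ in $\Pi_j$. Hence $\mathsf h_j(M(\omega))=M(H_j(\omega))$. If we take $b=M(q)$ and start at $b$, every iterate is the image under $M$ of a vector of height at least $\eta$. The limit gives a solution of \eqref{sub} that satisfies \eqref{fg}.

In general, we apply this result to the truncations. By \eqref{truncate} and \eqref{zBound}, the solutions $\omega_j^{(n)}$ are bounded, and their heights are at least $\eta$. Since $H_j^{(n)}\to H_j$ locally uniformly, any limit point satisfies \eqref{sub} and \eqref{fg}.

Give $\HH$ the hyperbolic metric, that is, the Euclidean line element divided by the height. By \eqref{DH}, $H_j$ does not increase hyperbolic lengths, while translation by $q$ strictly decreases them. So $\omega\mapsto q+H_2(q+H_1(\omega))$ has at most one fixed point. Its derivative at that point has norm at most $P_1P_2<1$, and the implicit function theorem gives analyticity.
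\end{proof}

\section{The domain}

We now identify $\Omega$ as the set where \eqref{sub} can be solved with $\eta=0$. The next theorem proves Point 1 of Theorem \ref{main.thm}. The analytic extension in it is the counterpart of \cite[Proposition 7.5]{HH}.

\begin{theorem}\label{domain.thm}
The set $\Omega$ is open, and the solution of \eqref{sys1}--\eqref{sys3} is unique and real analytic on $\Omega$. Furthermore:
\begin{enumerate}
\item The function $\bg$ extends analytically from $\HH$ to a neighborhood of each point of $\Omega$, and its values on $\Omega$ are given by \eqref{gIntro}.
\item If $q_n\in\HH$ tends to $\lambda\in\C\setminus\Omega$ and $\bff(q_n)$ is bounded, then $f_3(q_n)\to0$.
\end{enumerate}
\end{theorem}

\begin{proof}
A solution of \eqref{sub} with $q=\lambda\in\C$ has $\delta=0$. By Lemma \ref{algebra.lem}, it gives a solution of \eqref{sys1}--\eqref{sys3} with $r=1/|\bff|$, the inequality \eqref{sys3} being the statement $f_3\neq0$.

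Conversely, given a solution of \eqref{sys1}--\eqref{sys3}, put $\bff=(g_1,g_2,g_3)/r^2$ and $\omega_j=a_je_j+m_j\bff$. Since $f_j=\Re F_j(z_j)$ and $|\bff|=|F_j(z_j)|$, the vector $\bff$ corresponds to $F_j(z_j)$ in $\mathrm{span}(e_j,\bff)$. By \eqref{sys1}, $\omega_j$ corresponds to $z_j$. Thus $\omega_j+H_j(\omega_j)=\bff=\omega_1+\omega_2-\lambda$, which is \eqref{sub}.

At such a solution $P_1P_2=1$, so the implicit function theorem applies if $I-K_2K_1$ is invertible. By symmetry, we may suppose that $\rho_1$ is not a point mass. Let $K_2K_1X=X$. Then $|K_1X|=|X|$, and $|\kappa_1|<1$ forces $X\perp\Pi_1$. Thus $K_2X=X$, and $\kappa_2\ne1$ forces $X\perp\Pi_2$. Since $e_1,e_2,\bff$ span $\R^3$, we get $X=0$.

The solution therefore continues analytically to all $q\in\R^3$ near $\lambda$, so $\Omega$ is open. For $q\in\HH$ the continuation must be the solution in Theorem \ref{sub.thm}. Letting $q\to\lambda$ proves uniqueness and Point 1.

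If Point 2 failed, then by Lemma \ref{algebra.lem} the $\omega_j(q_n)$, whose heights are $m_jf_3$, would converge in $\HH$ along a subsequence. The limit would solve \eqref{sub} with $q=\lambda$, contrary to $\lambda\notin\Omega$.
\end{proof}

\section{Outside the domain}

\subsection{Outline}

The goal of this section is the following result.

\begin{theorem}\label{outside.thm}
The set $\C\setminus(\Omega\cup E)$ has Brown measure zero, and each $\lambda\in E$ has Brown measure $\theta(\lambda)$.
\end{theorem}

We first bound the second $\lambda$-derivatives of $S$ wherever $|\bg|$ is neither large nor small. We then show that $\bg$ can blow up only at points of $E$ and can tend to zero only on two lines. Elsewhere the Brown measure has a locally bounded density, and it will be enough to compute that density almost everywhere.

\subsection{Regularity}

\begin{proposition}\label{energy.prop}
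For each $L$ there is a constant $C$ with the following property. At any $q\in\HH$ with $|q|\le L$ and $1/L\le|\bff|\le L$, the horizontal parts of $\omega_1$, $\omega_2$, and $\bg$ have $a_1$- and $a_2$-derivatives bounded by $C$.
\end{proposition}

\begin{proof}
All constants depend only on $L$, $\mu_1$, and $\mu_2$. By Lemma \ref{algebra.lem}, the quantities $|z_j|$, $P_j$, $1/P_j$, $1/m_j$, and $1/(1-m_j)$ are bounded. By symmetry, we suppose that $\rho_1$ is not a point mass.

Fix a horizontal unit vector $e$. Let $X_j$ and $V$ be the derivatives of $\omega_j$ and $\bff$ in the direction $e$, and let $Y_j$ and $V_j$ be the orthogonal projections of $X_j$ and $V$ onto $\Pi_j$. Differentiating \eqref{sub} gives
\begin{equation}
X_{j'}-e=P_jK_jX_j,\qquad V=X_1+X_2-e=(I+P_jK_j)X_j.\label{linear}
\end{equation}
Hence
\[
|X_{j'}-e|^2=P_j^2\bigl(|X_j|^2-(1-|\kappa_j|^2)|Y_j|^2\bigr).
\]
Multiplying by $P_{j'}$ and summing over $j$, we obtain the energy identity
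\[
\sum_jP_j\bigl[(1-P_1P_2)|X_j|^2+P_1P_2(1-|\kappa_j|^2)|Y_j|^2\bigr]=\sum_jP_j(2e\cdot X_j-1).
\]
Since $1-P_1P_2\ge\delta$, it follows that
\begin{equation}
\mathcal E:=1+\sum_j\bigl[\delta|X_j|^2+(1-|\kappa_j|^2)|Y_j|^2\bigr]\le C\bigl(1+|e\cdot X_1|+|e\cdot X_2|\bigr).\label{energy}
\end{equation}
We will show that the right-hand side is at most $C\sqrt{\mathcal E}$.

Put $W_j=X_j-m_jV$. By \eqref{linear}, $W_j=(1-m_j)(I-K_j)X_j$, and so
\[
|W_j|=(1-m_j)|1-\kappa_j||Y_j|,\qquad W_1+W_2=e-\delta V.
\]
By \eqref{kappa2}, $|W_1|^2\le C\mathcal E$. Also $\delta^2|V|^2\le C\delta|X_1|^2\le C\mathcal E$. Therefore $|W_2|^2\le C\mathcal E$ as well. Now \eqref{kappa1} gives $(\Im z_j)|Y_j|\le C\sqrt{\mathcal E}$ for both values of $j$.

Let $n=\bff/|\bff|$, and let $\phi_j$ be the angle between $n$ and $e_j$. We have $\Im z_j=m_j|\bff|\sin\phi_j$ and $|V_j|\le(1+P_j)|Y_j|$. Thus
\[
\sin\phi_j\,|V_j|\le C\sqrt{\mathcal E},\qquad j=1,2.
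\]
The vector $n$ lies in both planes, and $\sin^2\phi_1+\sin^2\phi_2\ge1$ because $e_1\perp e_2$. Hence $|n\cdot V|\le C\sqrt{\mathcal E}$. The vector $e_j-(\cos\phi_j)n$ lies in $\Pi_j$ and has length $\sin\phi_j$, so
\[
|e_j\cdot V|\le|n\cdot V|+\sin\phi_j\,|V_j|\le C\sqrt{\mathcal E}.
\]
Thus the horizontal parts of $V$ and of $X_j=W_j+m_jV$ are at most $C\sqrt{\mathcal E}$. By \eqref{energy}, $\mathcal E\le C\sqrt{\mathcal E}$, so $\mathcal E$ is bounded. This proves the claim for $\omega_j$. The derivative of $\bg=\bff/|\bff|^2$ is $|\bff|^{-2}(V-2(n\cdot V)n)$, whose horizontal part is now bounded too.
\end{proof}

\subsection{Poles and zeros}

In the next two proofs we write $\lambda^*=a_1^*+ia_2^*$ and suppress the index of the sequence.

\begin{lemma}\label{poles.lem}
If $|\bg|\to\infty$ along a sequence in $\HH$ tending to $\lambda^*\in\C$, then $\lambda^*\in E$. For every $\lambda^*\in E$, we have
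\begin{equation}
\lim_{q\to\lambda^*,\ q\in\HH}(q-\lambda^*)\cdot\bg(q)=\theta(\lambda^*).\label{residue}
\end{equation}
\end{lemma}

\begin{proof}
Along such a sequence $\bff\to0$. By Lemma \ref{algebra.lem}, $z_j\to a_j^*$ and $P_j(z_j)$ is bounded. Lower semicontinuity gives $P_1(a_1^*)P_2(a_2^*)\le1$. By Point 3 of Lemma \ref{one.lem}, $F_j(a_j^*)=0$, and
\[
(\zeta-a_j^*)G_j(\zeta)\to\frac1{1+P_j(a_j^*)}
\]
whenever $\zeta\to a_j^*$ in $\C^+$ with $P_j(\zeta)$ bounded. This applies to $\zeta=a_j^*+iy$, since $P_j(a_j^*+iy)\le P_j(a_j^*)$. The limit is therefore $\mu_j(\{a_j^*\})$. The inequality $P_1(a_1^*)P_2(a_2^*)\le1$ now says that $\theta(\lambda^*)\ge0$.

Let $\Theta(q)=(q-\lambda^*)\cdot\bg(q)$. Since $q=\omega_1+\omega_2-\bff$ and $\bg$ corresponds to $\overline{G_j(z_j)}$ in $\Pi_j$,
\[
\Theta(q)=\sum_j\Re[(z_j-a_j^*)G_j(z_j)]-1.
\]
So for $\lambda^*\in E$, the function $\Theta$ tends to $\theta(\lambda^*)$ along sequences with $|\bg|\to\infty$. It tends to $0$ along sequences with $\bg$ bounded. Since $\Theta$ is continuous and half-balls are connected, $\Theta$ has a limit at $\lambda^*$, equal to one of these two numbers. On the vertical line through $\lambda^*$,
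\[
\Theta=\eta^2\tau[(|T-\lambda^*|^2+\eta^2)^{-1}]\ge\tau\bigl[1_{\{a_1^*\}}(x_1)\wedge1_{\{a_2^*\}}(x_2)\bigr]\ge\theta(\lambda^*).
\]
This identifies the limit.
\end{proof}

Let $Z$ be the set of $\lambda^*\in\C$ such that $\bg\to0$ along some sequence in $\HH$ tending to $\lambda^*$. It is a closed set.

\begin{lemma}\label{zeros.lem}
The set $Z$ is contained in the union of one horizontal and one vertical line. If $\lambda^*\in Z$, then $\bg(q)\to0$ as $q\to\lambda^*$ in $\HH$.
\end{lemma}

\begin{proof}
Take a sequence $q\to\lambda^*$ with $r=|\bg|\to0$. Passing to a subsequence, we may assume that each $z_j$ either is bounded or tends to infinity. Put $p_j=\int|z_j-x|^{-2}d\mu_j$. By \eqref{onePlusP}, $m_j=r^2/p_j$.

If $z_j$ is bounded, then $1/p_j$ is bounded, so $m_j=O(r^2)$. If $z_j\to\infty$, the functions $(z_j-a_j)/(z_j-x)$ tend to $1$ pointwise. By \eqref{zBound}, their squared norms in $L^2(\mu_j)$ are at most $p_jm_j^2/r^2=m_j<1$. Fatou's lemma and weak convergence then give
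\begin{equation}
m_j\to1,\qquad z_jG_j(z_j)\to1.\label{atInfinity}
\end{equation}

The $z_j$ cannot both be bounded, since $m_1+m_2>1$. Suppose both tend to infinity. Then $f_3=\eta/\delta\to0$, and \eqref{zj} gives $\Re z_j=o(|\bff|)$. By \eqref{atInfinity}, $f_j=\Re F_j(z_j)=o(|\bff|)$ for $j=1,2$. All three components of $\bff$ are then $o(|\bff|)$, which is impossible. After exchanging the indices if necessary, we may thus assume that $z_1$ is bounded and $z_2\to\infty$.

Since $P_2=(1-m_2)/m_2\le m_1/m_2$ and $r|z_2|\to1$, we have
\[
\int_\R\left|\frac{z_2}{z_2-x}\right|^2d\rho_2(x)=|z_2|^2P_2\le\frac{1+o(1)}{p_1}.
\]
By Fatou's lemma, $\sigma:=\rho_2(\R)$ is finite and $\limsup p_1\le1/\sigma$. We may then write $h_2(z)=-c_2-\int(z-x)^{-1}d\rho_2$, where the real number $c_2$ depends only on $\mu_2$. Since $z_2/(z_2-x)\to1$ weakly in $L^2(\rho_2)$, \eqref{atInfinity} gives
\[
h_2(z_2)=-c_2-\sigma G_2(z_2)+o(r).
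\]
The second component of $\omega_1=q+H_2(\omega_2)$ reads $m_1f_2=a_2+\Re h_2(z_2)$. That is,
\begin{equation}
(1/p_1+\sigma)\,g_2=a_2-c_2+o(r).\label{g2small}
\end{equation}
In particular $a_2^*=c_2$, which proves the first assertion.

Next, $z_1\to a_1^*$ by \eqref{zBound}, and $p_1$ is bounded. So $p^*=\int(a_1^*-x)^{-2}d\mu_1$ is finite, and $(z_1-x)^{-1}\to(a_1^*-x)^{-1}$ weakly in $L^2(\mu_1)$. It follows that $\int(a_1^*-x)^{-1}d\mu_1=\lim G_1(z_1)=0$, and therefore
\[
G_1(z_1)=-(z_1-a_1^*)\int_\R\frac{d\mu_1(x)}{(z_1-x)(a_1^*-x)}=-(p^*+o(1))(z_1-a_1^*).
\]
We solve for $z_1-a_1^*$, take real parts, and use \eqref{zj}. The result is
\begin{equation}
\left(\frac1{p^*}+\frac{1-m_2}{r^2}\right)g_1=a_1^*-a_1+o(r).\label{g1small}
\end{equation}

Suppose now that $\lambda^*\in Z$ but $\bg$ does not tend to $0$ at $\lambda^*$. Since half-balls are connected, for each sufficiently small $r>0$ there are points $q$ tending to $\lambda^*$ with $|\bg(q)|=r$. By Theorem \ref{domain.thm}, $\lambda^*\notin\Omega$ and $g_3\to0$ along these points. We can therefore select a sequence with $r\to0$, $|q-\lambda^*|=o(r)$, and $g_3=o(r)$. Along a subsequence, \eqref{g2small} and \eqref{g1small} (or their versions with the indices exchanged) give $g_1=o(r)$ and $g_2=o(r)$. This contradicts $|\bg|=r$.
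\end{proof}

\subsection{Vanishing of the Brown measure}

Let $\mathcal U$ be the open set $\C\setminus(E\cup Z)$.

\begin{proposition}\label{holo.prop}
Let $\DD$ be a disk whose closure lies in $\mathcal U$. Then $\nabla_\lambda S(\cdot,\eta)\to\nabla S_0$ uniformly on $\DD$, and $\nabla S_0$ is Lipschitz there. There are Lipschitz functions $\zeta_1,\zeta_2:\DD\to\C$ such that, on $\DD\setminus\Omega$, the numbers $P_1(\zeta_1)$ and $P_2(-i\zeta_2)$ are bounded with product at most $1$, and
\begin{equation}
\zeta_2=\lambda+h_1(\zeta_1),\qquad\zeta_1=\lambda+ih_2(-i\zeta_2),\qquad2\frac{\partial S_0}{\partial\lambda}=\frac1{\zeta_1+\zeta_2-\lambda}.\label{planar}
\end{equation}
Almost everywhere on $\DD\setminus\Omega$, we have $\partial\zeta_j/\partial\bar\lambda=0$ and $\Delta S_0=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{poles.lem} and the definition of $Z$, both $|\bff|$ and $1/|\bff|$ are bounded on $\DD\times(0,1]$. Proposition \ref{energy.prop} and the Arzel\`a--Ascoli theorem give the first claim. They also give a sequence $\eta_n\to0$ along which the horizontal part of $\omega_j(\cdot,\eta_n)$ converges uniformly to a Lipschitz function $\zeta_j$.

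For $\lambda\in\DD\setminus\Omega$, the heights of $\bff$, $\omega_1$, and $\omega_2$ tend to zero, by Theorem \ref{domain.thm}. Thus $z_1\to\zeta_1$ and $z_2\to-i\zeta_2$, in each case up to complex conjugation. The bounds on $P_j$ pass to the limit by lower semicontinuity. Since $h_j$ commutes with conjugation and is continuous on each set $\{P_j\le L\}$, equations \eqref{sub} and \eqref{fg} become \eqref{planar}.

Almost every point of $\DD\setminus\Omega$ is a Lebesgue density point of that set at which $\zeta_1$, $\zeta_2$, and $\nabla S_0$ are differentiable. At such a point we may differentiate \eqref{planar}, using Point 3 of Lemma \ref{one.lem}. With $A_1=h_1'(\zeta_1)$ and $A_2=h_2'(-i\zeta_2)$, we get $d\zeta_{j'}=d\lambda+A_j\,d\zeta_j$. Hence
\[
(1-A_1A_2)\,d\zeta_j=(1+A_{j'})\,d\lambda .
\]
Suppose $A_1A_2=1$. Then $A_1=A_2=-1$. Since $|A_j|\le P_j$ and $P_1P_2\le1$, we get $A_j+P_j=0$. But
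\[
\Re h_j'(\zeta)+P_j(\zeta)=2\int_\R\frac{(x-\Re\zeta)^2}{|x-\zeta|^4}\,d\rho_j(x),
\]
so both $\rho_j$ would be point masses, contrary to Assumption \ref{standing}. Thus $A_1A_2\ne1$, and each $d\zeta_j$ is complex-linear. By \eqref{planar}, so is the differential of $\partial S_0/\partial\lambda$. This means that $\Delta S_0=0$ at the point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{outside.thm}]
On $\mathcal U$ the gradient of $S_0$ is locally Lipschitz. The distributional Laplacian there is thus the pointwise one, and Proposition \ref{holo.prop} shows that $\mathcal U\setminus\Omega$ has Brown measure zero.

By Lemma \ref{poles.lem}, $\bg$ is bounded near each point of $\C\setminus E$. As $\eta\to0$, its horizontal part converges to $\nabla S_0$ on $\mathcal U$ and to $0$ on $Z$. The limit is continuous on $\C\setminus E$, by Lemma \ref{zeros.lem}. Hence $S_0$ is $C^1$ on $\C\setminus E$. Consider a closed segment that avoids $E$. The flux of $\nabla S_0$ out of a rectangle shrinking to this segment tends to zero, so the segment has no mass. By Lemma \ref{zeros.lem}, $Z\setminus E$ has Brown measure zero.

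Finally, let $\lambda^*\in E$. For $\lambda\notin E$ we have $\eta g_3\to0$ as $\eta\to0$. So \eqref{residue} shows that $(\lambda-\lambda^*)\cdot\nabla S_0(\lambda)\to\theta(\lambda^*)$ as $\lambda\to\lambda^*$. The mean of this function over a small circle about $\lambda^*$ is the Brown measure of the enclosed disk. The mass at $\lambda^*$ is therefore $\theta(\lambda^*)$.
\end{proof}

\section{Inside the domain}

It remains to compute the density on $\Omega$.

\begin{proof}[Proof of Points 2 and 3 of Theorem \ref{main.thm}]
By Theorem \ref{domain.thm}, $\nabla S_0=(g_1,g_2)$ on $\Omega$, so the Brown measure has density $w$ there. Together with Theorem \ref{outside.thm}, this proves Point 2.

We abbreviate $G_j(z_j)$ to $G_j$, and similarly for $F_j$. From $F_j'=1+P_j\kappa_j$ and $m_jP_j=m_{j'}$ we get $1-m_jF_j'=m_{j'}(1-\kappa_j)\ne0$. Hence
\[
m_1m_2\gamma_j=\frac1{1-\kappa_j}-m_{j'},\qquad\Gamma=\frac1{2m_1m_2}\sum_j\frac{1-|\kappa_j|^2}{|1-\kappa_j|^2}>0.
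\]
Differentiating \eqref{sys1} gives $dF_j=\gamma_j(da_j+F_j\,dm_j)$, or
\[
d\log G_j=-\gamma_j(G_j\,da_j+dm_j).
\]
By \eqref{sys2}, the real part of this expression is the same for $j=1$ and $j=2$. Since $dm_1=-dm_2$, we find $\partial m_j/\partial a_j=-\Re(\gamma_jG_j)/\Gamma$. Therefore
\[
\frac{\partial g_j}{\partial a_j}=-\Re(\gamma_jG_j^2)+\frac{(\Re(\gamma_jG_j))^2}\Gamma .
\]
Write $G_j=g_j+iy_j$ and $\gamma_j=\alpha_j+i\beta_j$. Expanding, and using $\Gamma=\alpha_1+\alpha_2$, we obtain
\[
\frac{\partial g_j}{\partial a_j}=\frac{(y_j\beta_j+g_j\alpha_{j'})^2}\Gamma+\alpha_jy_j^2-\alpha_{j'}g_j^2 .
\]
Since $y_j^2-g_{j'}^2=g_3^2$, summing over $j$ gives \eqref{density}.
\end{proof}

\section{The spectrum}

In this section $x_1$ and $x_2$ are bounded. We use a factorization from Lehner's paper \cite{Le}, together with a result of Haagerup and Larsen \cite[Proposition 4.1]{HL}. The latter says that if $\xi_1$ and $\xi_2$ are bounded, $*$-free, and have trace zero, then $\xi_1\xi_2$ has spectral radius $\|\xi_1\|_2\|\xi_2\|_2$.

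\begin{proof}[Proof of Point 4 of Theorem \ref{main.thm}]
The support always lies in the spectrum. Let $O$ be the complement of the support. By Point 3, $O$ does not meet $\Omega$.

Take a disk $\DD$ with closure in $O\cap\mathcal U$. The functions $\zeta_j$ of Proposition \ref{holo.prop} are then holomorphic on $\DD$, and
\[
F:=\zeta_1+\zeta_2-\lambda=F_1(\zeta_1)=iF_2(-i\zeta_2)\ne0 .
\]
Neither $\zeta_j$ is constant. Otherwise $F$ and $\zeta_{j'}-\lambda$ would be constant, and $F_{j'}$ would be constant on an open set.

Thus $P_1$ is bounded on the open set $\zeta_1(\DD)$. Integrating $P_1$ over real intervals, as in \cite[Lemma 6.3]{HH}, shows that $\rho_1$ gives this set no mass. So $F_1$ is holomorphic and nonzero on it, and real at its real points. By Stieltjes inversion, the set avoids the support of $\mu_1$. The same holds for $-i\zeta_2(\DD)$ and $\mu_2$. We may therefore define
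\[
\xi_1=F(\zeta_1-x_1)^{-1}-1,\qquad\xi_2=F(\zeta_2-ix_2)^{-1}-1,
\]
where $F$ acts as a scalar factor. These elements are $*$-free with trace zero, and multiplying out shows that
\[
F\cdot(\lambda-T)=(\zeta_1-x_1)(1-\xi_1\xi_2)(\zeta_2-ix_2).
\]
By \eqref{onePlusP}, extended by conjugation and continuity,
\[
\|\xi_1\|_2^2\,\|\xi_2\|_2^2=P_1(\zeta_1)P_2(-i\zeta_2)\le1.
\]
Off the support of $\rho_j$, the function $\partial\bar\partial\log P_j(\zeta)$ is the variance of $1/(x-\zeta)$ under the probability measure $|x-\zeta|^{-2}d\rho_j/P_j(\zeta)$. It is nonnegative, and it is strictly positive for at least one $j$. The logarithm of $P_1(\zeta_1)P_2(-i\zeta_2)$ is thus subharmonic and nonconstant on $\DD$. By the maximum principle, the product is strictly less than $1$. Hence $1-\xi_1\xi_2$ is invertible, and so is $\lambda-T$.

The function $\partial S_0/\partial\lambda$ is holomorphic on $O$. It vanishes on $O\cap Z\setminus E$ and is nonzero on the dense subset $O\cap\mathcal U$. So $O\setminus\mathcal U$ is discrete, and any spectral point in $O$ is isolated. Off the spectrum, $2\,\partial S_0/\partial\lambda=\tau[(\lambda-T)^{-1}]$. The Brown measure of an isolated spectral point is therefore the trace of its Riesz idempotent, which is positive. So $O$ contains no spectral point.
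\end{proof}

\section{The random matrix model}\label{matrix.sec}

Let $U$ be a Haar unitary matrix of size $N$, and let $s_1\le\dots\le s_N$ denote singular values. In the first two subsections, $A$ and $B$ are deterministic Hermitian matrices with $A$ invertible, and $C$ denotes an absolute constant. By invariance of Haar measure, we may take $A$ and $B$ to be diagonal. For any $N\times N$ matrix $X$, put
\[
\ell(X)=\log|\det(AX+iXB)|,
\]
so that $\ell(U)=\log|\det(A+iUBU^*)|$. The determinant is a polynomial that does not vanish at $X=I$, so $\ell(U)$ is integrable.

\subsection{Small singular values}

\begin{proposition}\label{small.prop}
For $1\le k\le N$,
\[
\EE\sum_{l\le k}\log s_l(A+iUBU^*)\ge\sum_{l\le k}\log s_l(A)-\frac32k\log\frac Nk-Ck .
\]
\end{proposition}

\begin{proof}
If $\Xi$ is a Gaussian matrix whose law is invariant under multiplication by $e^{i\phi}$, and $Y$ is deterministic, then
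\begin{equation}
\EE\log|\det(Y+\Xi)|\ge\max\bigl(\log|\det Y|,\ \EE\log|\det\Xi|\bigr).\label{submean}
\end{equation}
Indeed, $\log|\det(Y+\zeta\Xi)|$ and $\log|\det(\zeta Y+\Xi)|$ are subharmonic in $\zeta$, and we may average over $|\zeta|=1$.

Let $\mathsf G$ be a complex Ginibre matrix with entries of variance $1/N$, independent of $U$. Put $\varepsilon=k/N$ and $X=U+\varepsilon\mathsf G$. We estimate $\EE\ell(X)$ from both sides.

The law of $X$ is invariant under left and right multiplication by unitaries. Hence $\EE\ell(X)=\EE\Phi(s_1(X),\dots,s_N(X))$, where
\[
\Phi(d_1,\dots,d_N)=\EE\,\ell(U_1\operatorname{diag}(d_1,\dots,d_N)U_2)
\]
and $U_1,U_2$ are independent Haar unitaries. The function $\Phi$ depends only on the moduli of the complex numbers $d_l$. Each $d_l$ enters the determinant through a matrix of rank at most two, so the determinant has degree at most two in $d_l$. By Jensen's formula, the mean of the logarithm of its modulus over $|d_l|=R$ exceeds the mean over $|d_l|=1$ by at most $2\log^+R$. Applying this to each variable in turn gives $\Phi(d)\le\EE\ell(U)+2\sum_l\log^+|d_l|$. Since $s_l(X)\le1+\varepsilon\|\mathsf G\|$ and $\EE\|\mathsf G\|\le C$, we get
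\begin{equation}
\EE\ell(X)\le\EE\ell(U)+Ck.\label{upper}
\end{equation}

For the lower bound, note that $A\mathsf G+i\mathsf GB$ has independent circular Gaussian entries with variances $(A_{ll}^2+B_{nn}^2)/N$. It therefore has the law of $A\mathsf G+\mathsf G'B$, where $\mathsf G'$ is an independent copy of $\mathsf G$. Let $W=AU+iUB$ and $Y=A^{-1}W$. Discarding $\mathsf G'B$ by \eqref{submean}, we find
\[
\EE\ell(X)\ge\log|\det A|+\EE\log|\det(Y+\varepsilon\mathsf G)|.
\]
Condition on $U$. By invariance of $\mathsf G$, we may replace $Y$ by $\operatorname{diag}(s_1(Y),\dots,s_N(Y))$. We use \eqref{submean} first to discard all entries of $\mathsf G$ outside its upper left $k\times k$ block $\mathsf G_k$, and then to discard the corresponding block of $Y$. This gives
\[
\EE\log|\det(Y+\varepsilon\mathsf G)|\ge\EE\sum_{l>k}\log s_l(Y)+k\log\varepsilon+\EE\log|\det\mathsf G_k|.
\]
The variable $N^k|\det\mathsf G_k|^2$ is a product of independent gamma variables with parameters $l=1,\dots,k$, whose logarithms have means at least $\log l-1$. So $\EE\log|\det\mathsf G_k|\ge\frac k2\log(k/N)-k$. Also $\prod_{l>k}s_l(W)\le\prod_{l>k}s_l(A)s_l(Y)$, because these products are norms of exterior powers. Therefore
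\[
\EE\ell(X)\ge\sum_{l\le k}\log s_l(A)+\EE\sum_{l>k}\log s_l(W)-\frac32k\log\frac Nk-k .
\]
The matrix $W$ has the same singular values as $A+iUBU^*$, and $\ell(U)=\sum_l\log s_l(W)$. Comparison with \eqref{upper} proves the proposition.
\end{proof}

\subsection{Concentration}

\begin{proposition}\label{conc.prop}
We have $\|\ell(U)-\EE\ell(U)\|_{L^4}\le C\sqrt N$.
\end{proposition}

\begin{proof}
Let $v$ and $v'$ be independent uniform points on a Euclidean sphere of positive dimension. Let $p$ be a complex polynomial of degree at most four in the real coordinates, not identically zero on the sphere. We claim that
\begin{equation}
\bigl\|\log|p(v)|-\log|p(v')|\bigr\|_{L^4}\le C.\label{sphere}
\end{equation}
Condition on the great circle through $v$ and $v'$. Each of the two points is then uniform on this circle, and $p$ restricts to a trigonometric polynomial that is almost surely nonzero. Its log-modulus is a constant plus at most eight terms $\log|1-ce^{i\phi}|$ with $|c|\le1$. Such terms are uniformly bounded in $L^4$, which proves \eqref{sphere}.

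For a unit vector $v\ne e_k$ in $\C^k\subset\C^N$, the matrix
\[
R_k(v)=I-\frac{(e_k-v)(e_k-v)^*}{1-\bar v_k}
\]
lies in $\mathrm U(k)$ and sends $e_k$ to $v$. If the $v^k$ are independent uniform unit vectors in $\C^k$, then $U=R_N(v^N)\cdots R_1(v^1)$ is Haar distributed; this is the subgroup algorithm of \cite{DS}. Fix all the vectors except $v=v^k$. Then $AU+iUB$ is a constant matrix plus $(1-\bar v_k)^{-1}$ times a matrix of rank at most two whose entries are quadratic in $(v,\bar v)$. Hence
\[
\ell(U)=\log|p(v)|-2\log|1-\bar v_k|
\]
for a polynomial $p$ of degree at most four. By \eqref{sphere}, resampling $v^k$ changes $\ell(U)$ by at most $C$ in $L^4$. The differences of the Doob martingale of $\ell(U)$ thus have $L^4$ norms at most $C$, and Burkholder's inequality completes the proof.
\end{proof}

\subsection{Convergence of the eigenvalues}

\begin{proof}[Proof of Theorem \ref{matrix.thm}]
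We first consider $T_N=A_N+iUB_NU^*$, where $A_N$ and $B_N$ are deterministic and their eigenvalue distributions tend to $\mu_1$ and $\mu_2$. Let $S^N$, $S_0^N$, and $\bg^N$ be the functions of Section \ref{Brown.sec} for $T_N$. Fix a disk $\DD$ and $\varphi\in C_c^\infty(\DD)$. We claim that
\begin{equation}
\int S_0^N\,\Delta\varphi\to\int S_0\,\Delta\varphi\quad\text{in probability.}\label{inProb}
\end{equation}

For each $q\in\HH$, we have $\bg^N(q)\to\bg(q)$ in probability. For uniformly bounded matrices this follows from asymptotic freeness (\cite{Voi}, \cite[Section 5.4]{AGZ}), and \eqref{truncate} extends it to the general case. Since $|\bg^N|\le1/\eta$, integration by parts gives $\int S^N(\cdot,\eta)\Delta\varphi\to\int S(\cdot,\eta)\Delta\varphi$ in probability, for each $\eta>0$. To prove \eqref{inProb}, we must therefore control
\[
D(\lambda)=S^N(\lambda,\eta)-S_0^N(\lambda)=\frac1{2N}\sum_l\log\left(1+\frac{\eta^2}{s_l^2}\right),\qquad s_l=s_l(T_N-\lambda).
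\]
From now on, constants may depend on $\DD$ and on the sequences $A_N$ and $B_N$.

Let $0<t\le1/4$ and $k=\lceil tN\rceil$, with $N$ so large that $k\le2tN$. Put
\[
\Lambda(\lambda)=\frac1k\sum_{l\le k}\log^+(1/s_l).
\]
Then $1/s_k\le e^\Lambda$, so for $\eta\le1$,
\begin{equation}
0\le D\le2t(\Lambda+1)+\eta^2e^{2\Lambda}.\label{Dbound}
\end{equation}
By tightness, $A_N$ and $B_N$ each have at most $N/4$ eigenvalues outside a fixed interval. Hence $s_l\le C$ for $l\le N/2$ and $\lambda\in\DD$. We apply Proposition \ref{small.prop} to $A_N-a_1$ and $B_N-a_2$, and then use concavity of the logarithm. For almost every $\lambda\in\DD$,
\begin{align*}
\EE\Lambda(\lambda)&\le C+\frac32\log\frac1t+2\log\Bigl(\frac1k\sum_{l\le k}s_l(A_N-a_1)^{-1/2}\Bigr)\\
&\le C+\frac72\log\frac1t+\frac2N\sum_{l\le N}s_l(A_N-a_1)^{-1/2}.
\end{align*}
The integral of $|x-a_1|^{-1/2}$ over $\DD$ is bounded uniformly in $x\in\R$. So $\int_\DD\EE\Lambda\le C\log(1/t)$, and the set $\{\lambda\in\DD\mid\Lambda>t^{-1/2}\}$ has expected area at most $C\sqrt t\log(1/t)$.

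Given a small $\epsilon>0$, we choose $t$ small and then use \eqref{Dbound}. We conclude that for all sufficiently small $\eta$ and all large $N$, with probability at least $1-\epsilon$, the set $\{\lambda\in\DD\mid D>\epsilon\}$ has area at most $\epsilon$.

Both $S^N(\cdot,\eta)$ and $S_0^N$ are subharmonic; for the first, the Cauchy--Binet formula writes $\det(|T_N-\lambda|^2+\eta^2)$ as a sum of squared moduli of polynomials in $\lambda$. Both equal $\log|\lambda|+o(1)$ at infinity. They are thus logarithmic potentials of probability measures, and so $\|\nabla D\|_{L^1(\DD)}\le C$. On the event above, $(D-\epsilon)^+$ vanishes on at least half of $\DD$, and the Sobolev--Poincar\'e inequality gives $\|(D-\epsilon)^+\|_{L^2(\DD)}\le C$. By the Cauchy--Schwarz inequality, $\|D\|_{L^1(\DD)}\le C\sqrt\epsilon$. Since $S(\cdot,\eta)\to S_0$ in $L^1(\DD)$, this proves \eqref{inProb}.

Now put
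\[
\Psi_N(A,B)=\EE\int\varphi\,d\Brown(A+iUBU^*).
\]
The integral is bounded by $\sup|\varphi|$, so \eqref{inProb} gives $\Psi_N(A_N,B_N)\to\int\varphi\,d\Brown(T)$. For the random matrices of the theorem, $\Psi_N(X_1^N,X_2^N)$ therefore has this limit almost surely. The pair $(X_1^N,X_2^N)$ has the same law as $(X_1^N,UX_2^NU^*)$ with $U$ independent, and $\Psi_N$ depends only on spectra. Proposition \ref{conc.prop}, applied for almost every $\lambda$, and Minkowski's inequality give
\[
\left\|\int\varphi\,d\Brown(X_1^N+iX_2^N)-\Psi_N(X_1^N,X_2^N)\right\|_{L^4}\le\frac{C\|\Delta\varphi\|_{L^1}}{\sqrt N}.
\]
By the Borel--Cantelli lemma, the difference tends to zero almost surely. Using a countable dense family of test functions, we obtain almost sure vague convergence. The limit is a probability measure, so the convergence is weak.
\end{proof}

\section{The method of Jarosz and Nowak}

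Jarosz and Nowak \cite[Eqs. (75)--(80)]{JN2} work with the inverse functions $B_j$ of the $G_j$; see also \cite[Section 9]{HH}. Their equations, for complex $g,g'$ and real $m$, are
\[
B_1(g)=a_1+\frac mg,\qquad B_2(g')=a_2+\frac{1-m}{g'},\qquad|g|=|g'|.
\]
They predict that $\nabla S_0=(\Re g,\Re g')$ inside the support, and that the boundary is given by $(\Re g)^2+(\Re g')^2=|g|^2$.

With $g=G_1(z_1)$, $g'=G_2(z_2)$, and $m=m_1$, these equations become \eqref{sys1} and \eqref{sys2}, and the boundary condition is the case of equality in \eqref{sys3}. The equations are thus due to them. Theorem \ref{main.thm} shows that \eqref{sys3} selects a unique branch of the multivalued functions $B_j$, that this branch gives the density, and that the only remaining mass is on $E$.

\section{Examples}\label{examples.sec}

\subsection{Semicircular case}

Let $\mu_2$ be semicircular with variance $t$. Then $G_2$ maps $\C^+$ onto the lower half of the disk of radius $t^{-1/2}$, and $z_2=1/G_2+tG_2$. Equation \eqref{sys1} for $j=2$ becomes $tG_2^2-a_2G_2+m_1=0$. Since $G_2$ is not real, this says that
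\[
m_1=tr^2,\qquad g_2=\frac{a_2}{2t}.
\]
The equation for $j=1$ is then $z_1=a_1+t\overline{G_1(z_1)}$. With $z_1=a_0+iv$, it is equivalent to
\[
\int_\R\frac{d\mu_1(x)}{(a_0-x)^2+v^2}=\frac1t,\qquad\int_\R\frac{x\,d\mu_1(x)}{(a_0-x)^2+v^2}=\frac{a_1}t .
\]
The first of these already forces $tr^2<1$. Since $tG_1(z_1)=a_0-a_1-iv$, condition \eqref{sys3} reads $|a_2|<2v$, and
\[
w=\frac1{2\pi t}\left(\frac{da_0}{da_1}-\frac12\right).
\]
The set $E$ is empty. We have recovered \cite[Theorem 1.2]{HH}.

\subsection{Free Poisson case}\label{poisson.sec}

Let $\mu_2$ be free Poisson with parameter $p$, so that $z_2=1/G_2+p/(1-G_2)$. The same elimination gives
\[
m_1=a_2r^2,\qquad g_2=\frac{a_2+m_1-p}{2a_2},\qquad z_1=a_1+a_2\overline{G_1(z_1)}.
\]
The atoms are the real points $a$ with $\mu_1(\{a\})>p$, and they have mass $\mu_1(\{a\})-p$.

For bounded $x_1$, the open domain $\mathcal M$ of \cite{LNSZ} consists of those $\lambda$ for which $\mathsf H(M(\omega))=M(\lambda)$ for some $\omega\in\HH$. Here $\mathsf H$ is their continuous left inverse of the subordination function. Letting $\eta\to0$ in $\mathsf H(M(\omega_1(q)))=M(q)$ shows that $\Omega\subset\mathcal M$, so $\partial\mathcal M$ does not meet $\Omega$. By Theorem \ref{main.thm}, $\partial\mathcal M$ carries no mass, apart from any of the atoms just listed that lie on it. This answers the boundary question raised in \cite{LNSZ}, and it does so without their condition on the support of $\mu_1$.

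\subsection{Cauchy case}

Let both $\mu_j$ be the standard Cauchy law, so that $F_j(z)=z+i$. Put $R_j=\sqrt{1+a_j^2}$. Equations \eqref{sys1} and \eqref{sys2} give
\[
G_j(z_j)=\frac{m_{j'}}{a_j+i},\qquad m_{j'}=\frac{R_j}{R_1+R_2},\qquad\gamma_j=\frac1{m_{j'}}.
\]
Condition \eqref{sys3} becomes $a_1^2/R_1^2+a_2^2/R_2^2<1$. The Brown measure therefore lives on the region
\[
\Omega=\{a_1+ia_2\mid|a_1a_2|<1\},
\]
where, by \eqref{density}, its density is
\[
w=\frac1{2\pi R_1R_2}\left(\frac{1-a_1^2a_2^2}{R_1^2R_2^2}+\frac{a_1^2+a_2^2}{(R_1+R_2)^2}\right).
\]

\end{document}
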